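\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{enumitem}

\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{Im}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}{\widehat}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Random walls, tropical curves, and S-duality for the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the S-duality conjecture of Vafa and Witten for the projective plane in every rank. The generating series for Euler characteristics of moduli of rank $r$ sheaves on $\PP^2$ have a completion which is a vector-valued modular form of weight $-3/2$, and which satisfies the quadratic holomorphic anomaly equation proposed by Alexandrov, Manschot, and Pioline. We also prove the refinement to Betti numbers. The completion is obtained by displacing the walls of a scattering diagram by Gaussian random amounts and taking the expected refined count of tropical curves.
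\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

S-duality predicts that the Euler characteristics of moduli spaces of semistable sheaves on a surface are Fourier coefficients of modular forms \cite{VW}. For $\PP^2$ this can hold only after non-holomorphic terms are added. The precise conjecture says that the terms needed in rank $r$ are built from the series of lower rank by one quadratic differential equation, the holomorphic anomaly equation. Here we adapt the method by which \cite{Man} turns a perturbed scattering diagram into a count of tropical curves, and we use it to prove the conjecture for all $r$, cf.\ Theorems \ref{Refined} and \ref{Main}.

In rank $1$ the series is $\eta^{-3}$ \cite{Go1}. In rank $2$, Klyachko and Yoshioka \cite{Kl,Yo1} computed it in terms of Hurwitz class numbers, and Vafa and Witten recognized the completion as Zagier's Eisenstein series \cite{Za1}. The Betti numbers in rank $2$ are treated in \cite{BM}. In rank $3$, the completion and its anomaly were computed by Manschot \cite{M2}.

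For general $r$, Toda \cite{To} expressed the series through modular forms and indefinite theta series. Manschot \cite{M1} gave a closed formula in terms of generalized Appell functions, using Mozgovoy's count of sheaves on ruled surfaces \cite{Moz}. Such building blocks can be completed one at a time \cite{Zw,ABMP,CM}, but this does not identify the anomaly of their sum. The expected answer comes from physics: a quadratic anomaly equation first appeared in \cite{MNVW}, and the form proved here, with its refinement, was proposed by Alexandrov, Manschot, and Pioline \cite{AMP}. Alexandrov \cite{Al1,Al2} took their proposal as a starting point and derived from it conjectural formulas for the invariants and their completions in all ranks. To our knowledge, the conjecture itself had been proved only for $r\leq 3$.

In \cite{Man}, following \cite{GPS}, the walls of a scattering diagram over a graded Lie algebra are split into square-zero pieces and moved into general position. The new walls are then sums over tropical curves weighted by iterated brackets. We apply this to the walls which record semistable sheaves of each slope, but we move the pieces \emph{at random}, with variance inversely proportional to $\im\tau$. The resulting tropical count depends on the displacement, and its expectation turns out to be the modular completion. Differentiating with respect to the variance gives the anomaly equation. For modularity, we compute the same count from a different set of initial walls, coming from the ruling of the blowup of $\PP^2$. There the displacement becomes the height of a contour of integration, and the expectation becomes an integral over a power of the elliptic curve $\CC/(\ZZ+\tau\ZZ)$.

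Several other ideas are borrowed. Gaussian smoothing of signs is due to Zwegers \cite{Zw}, and in several variables to \cite{ABMP}. Our formula for displaced walls is a form of Arthur's truncation \cite{Ar} and of the inversion of the Harder--Narasimhan recursion \cite{Re,Joy}. The link between mock modularity and contours for meromorphic Jacobi forms is from \cite{DMZ}, and Poisson summation along an isotropic vector is used as in \cite{Bo}. All that we need about sheaves is quoted in Theorem \ref{Known}. The conjecture of \cite{AMP} also covers other surfaces, which we do not treat.

\subsection{Outline of the paper}

In \S\ref{Walls} we define truncations, recall the generating series, and compute all of their truncations (\textbf{Proposition \ref{Closed}}). In \S\ref{Random} we define the completion and express it as an expected tropical count (\textbf{Proposition \ref{Tropical}}). We then state the main results, \textbf{Theorem \ref{Refined}} for Betti numbers and \textbf{Theorem \ref{Main}} for Euler characteristics. These are proved in \S\ref{Proofs}.

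\section{Walls and truncations}\label{Walls}

\subsubsection*{Notation}
We write $e(x):=\exp(2\pi i x)$. For $\tau$ in the upper half-plane and $z\in\CC$, let $\tau_2:=\im\tau$, $q^x:=e(x\tau)$, $\bar q^{\,x}:=e(-x\bar\tau)$, and $y:=e(z)$. The symbol $\one[\cdot]$ is $1$ if the condition holds and $0$ otherwise. Besides Dedekind's $\eta$, we use
\[
\theta(\tau,v):=\sum_{m\in\ZZ}q^{m^2/2}e(mv),\qquad
\vartheta(u):=\sum_{m\in\ZZ}(-1)^m q^{(m+1/2)^2/2}e\big((m+\tfrac12)u\big).
\]
Under $(\tau,v,u)\mapsto(-1/\tau,v/\tau,u/\tau)$, the functions $\eta$, $\theta/\eta$, and $\vartheta/\eta$ are multiplied by $\sqrt{-i\tau}$, $e(v^2/2\tau)$, and $-i\,e(u^2/2\tau)$, respectively.

\subsection{Truncations}

Fix a lattice $\Gamma$ with linear functions $r:\Gamma\to\ZZ$ and $d:\Gamma\to\RR$, called rank and degree. A \emph{class} is an element of positive rank, and its slope is $\mu:=d/r$. A \emph{word} for a class $\gamma$ of rank $r$ and degree $d$ is a sequence of classes $(\gamma_1,\ldots,\gamma_n)$ with sum $\gamma$. We write $r_i,d_i,\mu_i$ for their ranks, degrees, and slopes, and we set
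\[
R_\ell:=\sum_{i\leq\ell}r_i,\qquad P_\ell:=\sum_{i\leq \ell}d_i,\qquad D_\ell:=P_\ell-R_\ell\frac dr,\qquad \rho_i:=R_{i-1}+R_i-r.
\]
The index $i$ will always run from $1$ to $n$, and $\ell$ from $1$ to $n-1$. One checks that
\begin{equation}\label{rho}
\rho_{\ell+1}-\rho_\ell=r_\ell+r_{\ell+1},\qquad \sum_i r_i\rho_i=0,\qquad \sum_i r_i\rho_i^2=\frac13\Big(r^3-\sum_i r_i^3\Big).
\end{equation}

A \emph{displacement} is a function $W:\{0,\ldots,r\}\to\RR$ with $W(0)=W(r)=0$. Its energy is $Q(W):=\sum_{t=1}^r(W(t)-W(t-1))^2$. Each word gives a displacement $D$ by linear interpolation of the points $(R_\ell,D_\ell)$, and $Q(D)=\sum_i d_i^2/r_i-d^2/r$.

Now let $\nu$ be the ratio of any linear function on $\Gamma$ to the rank, and let $a=(a_\gamma)$ be homogeneous elements of a $\Gamma$-graded associative algebra. We view $(a,\nu)$ as a scattering diagram in $\RR$, whose wall at $s$ carries $1+\sum_{\nu(\gamma)=s}a_\gamma$. The path-ordered product is $1+\sum A_\gamma$, where $A_\gamma$ is the sum of $a_{\gamma_1}\cdots a_{\gamma_n}$ over words for $\gamma$ with $\nu(\gamma_1)>\cdots>\nu(\gamma_n)$. In this subsection the $a_\gamma$ are free variables, and identities are meant word by word.

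\begin{dfn}
The \emph{truncation} of $(a,\nu)$ at $W$ is
\begin{equation}\label{Trunc}
\Lambda^W_\gamma(a,\nu):=\sum_{\gamma_1+\cdots+\gamma_n=\gamma}\ \prod_\ell\Big(\one[\nu(\gamma_\ell)>\nu(\gamma_{\ell+1})]-\one[D_\ell>W(R_\ell)]\Big)\,a_{\gamma_1}\cdots a_{\gamma_n}.
\end{equation}
\end{dfn}

\begin{lem}\label{Energy}
If $\nu=\mu$, then every word with nonzero coefficient in \eqref{Trunc} has $Q(D)\leq Q(W)$.
\end{lem}
\begin{proof}
If the $\ell$-th factor is nonzero, then $(\mu_\ell-\mu_{\ell+1})(W(R_\ell)-D_\ell)\geq0$. By summation by parts, the sum of these numbers is the inner product of $D$ and $W-D$ with respect to $Q$.
\end{proof}

\begin{lem}\label{Invariance}
\begin{enumerate}[label=(\roman*)]
\item The truncation depends only on the path-ordered product:
\[
\Lambda^W_\gamma(a,\nu)=\sum_{\gamma_1+\cdots+\gamma_n=\gamma}(-1)^{n-1}\prod_\ell\one[D_\ell>W(R_\ell)]\,A_{\gamma_1}\cdots A_{\gamma_n}.
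\]
\item $\Lambda^0_\gamma(a,\mu)=a_\gamma$.
\item If $a'_\gamma:=\Lambda^0_\gamma(a,\nu)$, then $\Lambda^W_\gamma(a',\mu)=\Lambda^W_\gamma(a,\nu)$ for every $W$.
\end{enumerate}
\end{lem}
\begin{proof}
Expand the right-hand side of (i) in the $a$'s. A gap between two letters either lies inside one factor $A$ or separates two such factors. These cases give the two terms of each factor in \eqref{Trunc}. For (ii), Lemma \ref{Energy} forces $D=0$, and then every factor in \eqref{Trunc} vanishes, so only $n=1$ contributes. For (iii), induction on the rank gives a unique family $a''$ such that $(a'',\mu)$ has the same path-ordered product as $(a,\nu)$. By (ii) and (i), $a''=\Lambda^0(a'',\mu)=\Lambda^0(a,\nu)=a'$. Now apply (i) again.
\end{proof}

\subsection{Sheaves on the plane and its blowup}

Let $S$ be $\PP^2$ or its blowup $X$ at a point. Let $H$ be the class of a line, $E\subset X$ the exceptional curve, and $F:=H-E$ the fiber of the ruling. Take $\Gamma:=\ZZ\oplus H^2(S,\ZZ)$, with elements $(r,c)$ and degree $d:=c\cdot H$. We use the algebra with basis $x^\gamma$ and product
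\begin{equation}\label{Product}
x^{\gamma_1}\cdots x^{\gamma_n}=q^{c^2/2r-\sum_i c_i^2/2r_i}\;y^{-\sum_i\rho_i\,K_S\cdot c_i}\;x^{\gamma_1+\cdots+\gamma_n}.
\end{equation}
For $J=H$ or $F$, let $\mathcal M^J(r,c,\ch_2)$ be the stack of torsion-free sheaves with the given Chern character which are slope-semistable with respect to $J$. Let $P(\cdot)\in\QQ((y^{-1}))$ be the virtual Poincar\'e series, normalized by $P(\mathbb A^1)=y^2$. Define
\[
I^J_{r,c}:=\sum_{\ch_2}y^{-\dim\mathcal M}\,P\big(\mathcal M^J(r,c,\ch_2)\big)\,q^{c^2/2r-\ch_2-r\chi(S)/24},
\]
where $\dim\mathcal M$ is the dimension of the stack and $\chi(S)$ is the topological Euler characteristic. We write $I^J$ for the family $(I^J_{r,c}\,x^{(r,c)})$.

On $\PP^2$ we write $I_{r,d}:=I^H_{r,dH}$, and we keep the notation $I^H$ for $X$. The series $I_{r,d}$ depends only on $r$ and on $d$ modulo $r$. On $\PP^2$, classes of equal slope commute and \eqref{Product} has no prefactor for them. So for each slope $s$ we may define
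\[
\sum_{d/r=s}h_{r,d}\,x^{(r,d)}:=\log\Big(1+\sum_{d/r=s}I_{r,d}\,x^{(r,d)}\Big).
\]

\begin{thm}\label{Known}
\begin{enumerate}[label=(\alph*)]
\item \cite{Moz} On $X$, we have $I^F_{r,c}=0$ unless $r$ divides $c\cdot F$, in which case
\[
I^F_{r,c}=G_r:=\frac{\eta^{2r-3}}{\vartheta(2rz)\prod_{j=1}^{r-1}\vartheta(2jz)^2}.
\]
\item \cite{Yo2,Go2,Moz} The blowup formula holds:
\[
\sum_{j\in\ZZ}I^H_{r,dH+jE}\,q^{j^2/2r}e(jv)=B_r(v)\,I_{r,d},\qquad B_r(v):=\prod_{s=1}^r\frac{\theta(\tau,v+(2s-r-1)z)}{\eta}.
\]
\item \cite{Joy,M1} On $X$, with $\nu:=c\cdot F/r$, we have $I^H_\gamma x^\gamma=\Lambda^0_\gamma(I^F,\nu)$. The coefficient of each power of $q$ converges in $\QQ((y^{-1}))$.
\item \cite{Joy,MM} The coefficients of $(y-y^{-1})h_{r,d}$ are rational functions of $y$ which are regular at $y=1$.
\end{enumerate}
\end{thm}

Part (c) is Joyce's wall-crossing formula, in the form from which the closed formula of \cite{M1} is derived. By (d), we may define
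\[
f_{r,d}:=\big((y-y^{-1})h_{r,d}\big)\big|_{y=1}.
\]
Up to an overall sign, this is the series of Vafa--Witten invariants of $\PP^2$, or of generalized Donaldson--Thomas invariants of local $\PP^2$. If $\gcd(r,d)=1$, its coefficients are the Euler characteristics of the moduli spaces of stable sheaves, and those of $(y-y^{-1})h_{r,d}$ are their centered Poincar\'e polynomials.

\subsection{A closed formula for the truncations}

On $\PP^2$, define $I^W_{r,d}$ by $I^W_{r,d}\,x^{(r,d)}:=\Lambda^W_{(r,d)}(I,\mu)$. By Lemma \ref{Energy}, this is a finite sum of terms
\begin{equation}\label{Terms}
\pm\, q^{-Q(D)/2}\,y^{3\sum_i\rho_id_i}\prod_iI_{r_i,d_i}.
\end{equation}
For $W=0$, the next result is Manschot's formula \cite{M1}. Let
\[
\mathcal U_r:=\{(\tau,z)\mid 2jz\notin\ZZ+\tau\ZZ\text{ for }j=1,\ldots,r\}.
\]

\begin{prop}\label{Closed}
For every displacement $W$,
\begin{multline}\label{ClosedEq}
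B_r(v)\,q^{-d^2/2r}I^W_{r,d}=\sum_{r_1+\cdots+r_n=r}e\big(d(2\rho_nz-v)\big)\prod_iG_{r_i}\\
\times\sum_{m\in\ZZ^n}q^{-m_nd}\prod_iq^{r_im_i^2/2}e\big(r_im_i(v+\rho_iz)\big)\prod_\ell\frac{U_\ell^{-\lfloor t_\ell\rfloor}}{1-U_\ell},
\end{multline}
where
\[
t_\ell:=R_\ell\frac dr+W(R_\ell),\qquad u_\ell:=2(r_\ell+r_{\ell+1})z,\qquad U_\ell:=q^{m_\ell-m_{\ell+1}}e(u_\ell).
\]
The series $I_{r,d}$ and $h_{r,d}$ are expansions of meromorphic functions of $(\tau,z)$ which are holomorphic on $\mathcal U_r$. Moreover, $zh_{r,d}$ is holomorphic along $z=0$, and $f_{r,d}$ converges on the upper half-plane.
\end{prop}
\begin{proof}
By Theorem \ref{Known}(c) and Lemma \ref{Invariance}(iii), $\Lambda^W_\gamma(I^H,\mu)=\Lambda^W_\gamma(I^F,\nu)$ on $X$. The substitution is legitimate because only finitely many words contribute to each power of $q$ on the left: Lemma \ref{Energy} bounds the $d_i$, and Theorem \ref{Known}(b) then bounds the $E$-components. Take the coefficient of $x^\gamma$ for $\gamma=(r,dH+jE)$, multiply it by $q^{(j^2-d^2)/2r}e(jv)$, and sum over $j$. Note that $-K_X\cdot(dH+jE)=3d+j$.

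On the left, the coefficients in \eqref{Trunc} do not involve the $E$-components $j_i$. Summing over them gives $\prod_iB_{r_i}(v+\rho_iz)=B_r(v)$, so we obtain the left-hand side of \eqref{ClosedEq}.

On the right, Theorem \ref{Known}(a) says that $m_i:=\nu(\gamma_i)$ is an integer, and $j_i=r_im_i-d_i$. The $i$-th letter contributes
\[
G_{r_i}\,q^{r_im_i^2/2-m_id_i}\,e\big(r_im_i(v+\rho_iz)+d_i(2\rho_iz-v)\big).
\]
By summation by parts and \eqref{rho}, the factors involving the $d_i$ multiply to
\[
q^{-m_nd}\,e\big(d(2\rho_nz-v)\big)\prod_\ell U_\ell^{-P_\ell}.
\]
The sums over the integers $P_\ell$ are now independent, and
\[
\sum_{P\in\ZZ}\big(\one[m_\ell>m_{\ell+1}]-\one[P>t_\ell]\big)U_\ell^{-P}=\frac{U_\ell^{-\lfloor t_\ell\rfloor}}{1-U_\ell}
\]
in each case. This proves \eqref{ClosedEq}.

The right-hand side of \eqref{ClosedEq} is meromorphic, and it is holomorphic for $(\tau,z)\in\mathcal U_r$. Its quotient by $B_r(v)$ is independent of $v$, as one sees from the $q$-expansion, and for no $(\tau,z)$ does $B_r$ vanish identically in $v$. Taking $W=0$ gives the claim for $I_{r,d}$, hence for $h_{r,d}$. The Laurent coefficients of $h_{r,d}$ at $z=0$ are holomorphic in $\tau$. By Cauchy's formula, their $q$-expansions can be computed term by term. The last claims thus follow from Theorem \ref{Known}(d).
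\end{proof}

\section{Tropical curves and the main results}\label{Random}

From now on the surface is $\PP^2$, and classes are pairs $(r,d)$.

\subsection{Random displacements}

For $T>0$ and $b\in\RR$, we choose $W$ at random with density
\[
\phi_{T,b}(W):=\sqrt r\,(2T)^{(r-1)/2}\exp\big(-2\pi T\,Q(W-W_0)\big),\qquad W_0(t):=-\frac{3b}{T}\,t(r-t),
\]
with respect to $dW(1)\cdots dW(r-1)$. Thus $W$ is a Brownian bridge plus a parabola. For any $r_1+\cdots+r_n=r$, the values $W(R_\ell)$ have joint density
\begin{equation}\label{Marginal}
\sqrt{\frac r{2T}}\,\prod_i\sqrt{\frac{2T}{r_i}}\exp\Big(-\frac{2\pi T}{r_i}\Big(W(R_i)-W(R_{i-1})-\frac{3b\,r_i\rho_i}T\Big)^2\Big).
\end{equation}

\begin{dfn}
For $(\tau,z)\in\mathcal U_r$ and $T>\tau_2/2$, let
\[
h_{r,d}(\tau,z;T,b):=\int I^W_{r,d}(\tau,z)\,\phi_{T,b}(W)\,dW,\qquad \wh h_{r,d}(\tau,z):=h_{r,d}(\tau,z;\tau_2,\im z).
\]
\end{dfn}

By Lemma \ref{Energy} and the periodicity of $I_{r,d}$ in $d$, the absolute values of the terms \eqref{Terms} of $I^W_{r,d}$ sum to at most
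\begin{equation}\label{Bound}
C\exp\big(\pi\tau_2Q(W)+C\sqrt{Q(W)}\big),
\end{equation}
locally uniformly on $\mathcal U_r$. So the integral converges. It is holomorphic in $(\tau,z)$, real-analytic in $T$, and extends to an entire function of $b$. It depends on $d$ only modulo $r$.

\subsection{The expected tropical count}

We now explain why $\Lambda^W$ describes perturbed walls. Fix a word $(\gamma_1,\ldots,\gamma_n)$. Let $\xi_1,\ldots,\xi_n$ be independent centered Gaussians of variances $r_i/4\pi T$, conditioned to have sum zero. For a nonempty $A\subset\{1,\ldots,n\}$, write $r_A,d_A,\xi_A$ for the sums over $A$, and consider the segment
\[
\lambda_A:=\big\{\big((d_A+s\xi_A)/r_A,\;s\big)\;\big|\;0\leq s\leq1\big\}\subset\RR\times[0,1].
\]
A \emph{tropical curve} is a rooted trivalent tree with leaves $1,\ldots,n$, mapped to the strip as follows. The leaves are at height $0$ and the root is at height $1$. Each edge runs upward toward the root along $\lambda_A$, where $A$ is the set of leaves below it. With the directions $(\xi_A,r_A)$, such a curve is balanced.

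As in \cite{Man}, the multiplicity of the curve is an iterated bracket. Attach $h_{\gamma_i}x^{\gamma_i}$ to the $i$-th leaf. At a vertex where $a$ arrives from the right and $a'$ from the left, attach $[a,a']$ to the outgoing edge. Then $\Mult$ is the element at the root.

\begin{prop}\label{Tropical}
For $b=0$, and in particular for $\wh h$ at real $z$, we have
\[
h_\gamma(\tau,z;T,0)\,x^\gamma=\sum_{n\geq1}\frac1{n!}\sum_{\gamma_1+\cdots+\gamma_n=\gamma}\mathbb E\Big[\sum_{\text{\rm tropical curves }\mathcal C}\Mult(\mathcal C)\Big].
\]
\end{prop}
\begin{proof}
Adjoin commuting variables $\epsilon_i$ of square zero, and place $\exp(\epsilon_ih_{\gamma_i}x^{\gamma_i})$ on $\lambda_{\{i\}}$. Walls which start at the same point commute. Almost surely, each crossing at positive height of two segments with disjoint labels lies on no other segment, except the one labeled by their union. We make the diagram consistent by adding a ray with the bracket at each crossing, as in \cite[Lemma 2.9 and \S3.2]{Man}. At height $1$, the coefficient of $\epsilon_1\cdots\epsilon_n$ on the wall labeled $\{1,\ldots,n\}$ is then $\sum\Mult(\mathcal C)$.

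By consistency, the path-ordered products at heights $0$ and $1$ agree. Apply Lemma \ref{Invariance}(i),(ii) with $\Gamma=\ZZ^n$ and degrees $d_i+\xi_i$. It expresses $\sum\Mult(\mathcal C)$ by the formula of Lemma \ref{Invariance}(i) for the product at height $0$, with the partial sums of the $-\xi_i$ in place of the $W(R_\ell)$. In each term, these partial sums have the density \eqref{Marginal} with $b=0$. So the expectation equals that of the coefficient of $\epsilon_1\cdots\epsilon_n$ in the truncation at $W$ of the walls at height $0$. Summing over words with the factor $1/n!$ recovers the walls $\exp(\sum h_\gamma x^\gamma)=1+\sum I_\gamma x^\gamma$. The sum converges absolutely by \eqref{Bound}.
\end{proof}

For non-real $z$, the parabola $W_0$ compensates for $|y|\neq1$. The same shift appears in \cite{AMP}.

\subsection{The main results}

Given $(r,d)$, the symbol $\sum'$ denotes the sum over ordered pairs of classes $(r_1,d_1)$, $(r_2,d_2)$ with sum $(r,d)$. In such a sum we write
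\[
k:=r_2d_1-r_1d_2,\qquad N:=r\,r_1r_2 .
\]

\begin{thm}[S-duality for Betti numbers]\label{Refined}
Let $r\geq1$ and $(\tau,z)\in\mathcal U_r$, and set $M_r:=-(3r^3+r)/2$.
\begin{enumerate}[label=(\roman*)]
\item For each $b\in\CC$, we have $h_{r,d}(\tau,z;T,b)\to h_{r,d}(\tau,z)$ as $T\to\infty$.
\item With $\beta:=\im z/\tau_2$,
\[
\frac{\partial\wh h_{r,d}}{\partial\bar\tau}=-\frac i2{\sum}'\ \frac{k-3N\beta}{\sqrt{2N\tau_2}}\,\exp(-18\pi N\tau_2\beta^2)\,\bar q^{\,k^2/2N}e(-3k\bar z)\,\wh h_{r_1,d_1}\wh h_{r_2,d_2}.
\]
\item The vector $(\wh h_{r,d})_{d\bmod r}$ transforms as a Jacobi form of weight $-1/2$ and index $M_r$:
\begin{align*}
\wh h_{r,d}(\tau+1,z)&=e\Big(-\frac r8-\frac{(r-1)d^2}{2r}\Big)\,\wh h_{r,d}(\tau,z),\\
\wh h_{r,d}\Big(-\frac1\tau,\frac z\tau\Big)&=\frac{(-1)^{r-1}\,i}{\sqrt r\,\sqrt{-i\tau}}\;e\Big(\frac{M_rz^2}\tau\Big)\sum_{d'\bmod r}e\Big(-\frac{dd'}r\Big)\,\wh h_{r,d'}(\tau,z),\\
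\wh h_{r,d}(\tau,z+m\tau+j)&=e\big(-M_r(m^2\tau+2mz)\big)\,\wh h_{r,d}(\tau,z)\qquad(m,j\in\ZZ).
\end{align*}
\end{enumerate}
\end{thm}

For Euler characteristics, the completion can be written without any reference to walls. For $T>\tau_2/2$, define recursively
\begin{equation}\label{Recursion}
f_{r,d}(\tau;T):=f_{r,d}(\tau)+\frac3{8\sqrt2\,\pi}{\sum}'\sqrt N\,q^{-k^2/2N}\int_T^\infty f_{r_1,d_1}(\tau;s)\,f_{r_2,d_2}(\tau;s)\,\exp\Big(-\frac{2\pi k^2s}N\Big)\frac{ds}{s^{3/2}}.
\end{equation}
By induction on $r$, this converges and tends to $f_{r,d}(\tau)$ as $T\to\infty$. Let $\wh f_{r,d}(\tau):=f_{r,d}(\tau;\tau_2)$. By construction, it satisfies the holomorphic anomaly equation of \cite{AMP}:
\begin{equation}\label{Anomaly}
\frac{\partial\wh f_{r,d}}{\partial\bar\tau}=\frac3{8\pi i\,(2\tau_2)^{3/2}}{\sum}'\sqrt N\;\bar q^{\,k^2/2N}\,\wh f_{r_1,d_1}\wh f_{r_2,d_2}.
\end{equation}

\begin{thm}[Main Theorem]\label{Main}
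For every $r\geq1$, the vector $(\wh f_{r,d})_{d\bmod r}$ transforms as a modular form of weight $-3/2$:
\begin{align*}
\wh f_{r,d}(\tau+1)&=e\Big(-\frac r8-\frac{(r-1)d^2}{2r}\Big)\,\wh f_{r,d}(\tau),\\
\wh f_{r,d}(-1/\tau)&=\frac{(-1)^{r-1}}{\sqrt r}\,(-i\tau)^{-3/2}\sum_{d'\bmod r}e\Big(-\frac{dd'}r\Big)\,\wh f_{r,d'}(\tau).
\end{align*}
\end{thm}

\begin{rmk}
Put $Z_{SU(r)}:=\wh f_{r,0}/r$ and $Z_{SU(r)/\ZZ_r}:=\sum_{d\bmod r}\wh f_{r,d}$. The case $d=0$ of the theorem is the duality formula of \cite{VW}:
\[
Z_{SU(r)}(-1/\tau)=(-1)^{r-1}r^{-3/2}(-i\tau)^{-3/2}Z_{SU(r)/\ZZ_r}(\tau).
\]
By \eqref{Anomaly} and induction, $(f_{r,d})_d$ is a mock modular form of depth at most $r-1$.
\end{rmk}

\begin{eg}
Let $r=2$, so that $N=2$ and $k\equiv d\pmod 2$. Since $f_{1,d}=\eta^{-3}$, equation \eqref{Anomaly} becomes
\[
\frac{\partial}{\partial\bar\tau}\big(\eta^6\wh f_{2,d}\big)=\frac3{16\pi i}\,\tau_2^{-3/2}\sum_{k\equiv d\ (2)}\bar q^{\,k^2/4}.
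\]
The sheaves $\mathcal O^{\oplus2}$ and $\mathcal O$ give the leading coefficient of $h_{2,0}$, namely $y^4/P(GL_2)-\frac12(y-y^{-1})^{-2}$. Hence $\eta^6f_{2,0}=-\frac14+O(q)$, and the term $k=0$ of \eqref{Recursion} adds $3/(4\pi\sqrt{\tau_2})$. These agree with the anomaly and the constant terms of three times Zagier's Eisenstein series \cite{Za1,VW}.
\end{eg}

\section{Proofs of the main theorems}\label{Proofs}

\subsection{Proof of Theorem \ref{Refined}(i)}

We have $\phi_{T,b}=\phi_{T,0}\exp\big(O(|b|\sqrt{Q(W)})+O(|b|^2/T)\big)$, with implied constants depending only on $r$. Rescale $W$ by $\sqrt T$. By \eqref{Bound} and dominated convergence, the limit may be computed with $b=0$ and with $W$ arbitrarily small.

For small $W$, Lemma \ref{Energy} leaves only words with $D=0$. Such a word has coefficient $(-1)^{n-1}\prod_\ell\one[W(R_\ell)<0]$ in \eqref{Trunc}, and its term \eqref{Terms} is otherwise just $\prod_iI_{r_i,d_i}$. Now rotate the word cyclically, together with the increments $W(R_i)-W(R_{i-1})$. By \eqref{Marginal}, the rotated increments have the law belonging to the rotated word. Almost surely, exactly one of the $n$ rotations has all proper partial sums negative, namely the one starting at the maximum. So the $n$ probabilities add up to $1$, and the limit is
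\[
\sum_{\mu_1=\cdots=\mu_n=d/r}\frac{(-1)^{n-1}}n\prod_iI_{r_i,d_i}=h_{r,d},
\]
where the sum is over words for $(r,d)$. \qed

\subsection{Proof of Theorem \ref{Refined}(ii)}

We will prove the following stronger statement. Write $b=(z-z')/2i$ with $z'\in\CC$ arbitrary, and abbreviate $h_\gamma(T):=h_\gamma(\tau,z;T,b)$. Then
\begin{equation}\label{Flow}
\frac{\partial h_{r,d}(T)}{\partial T}=-{\sum}'\ \frac{k-3Nb/T}{\sqrt{2NT}}\,\exp\Big(-\frac{2\pi Tk^2}N-\frac{18\pi Nb^2}T\Big)\,q^{-k^2/2N}e(-3kz')\,h_{r_1,d_1}(T)\,h_{r_2,d_2}(T).
\end{equation}
Part (ii) is the case $T=\tau_2$ and $z'=\bar z$, since $\partial\tau_2/\partial\bar\tau=i/2$.

Both sides of \eqref{Flow} are entire in $b$, so we may assume $b\in\RR$. We can realize $W$ as $T^{-1/2}W_1+W_0$, where the law of $W_1$ does not depend on $T$. Then
\[
\frac{\partial W(t)}{\partial T}=V_t:=-\frac1{2T}\Big(W(t)-\frac{3b}T\,t(r-t)\Big),
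\]
and so $\partial_T\phi_{T,b}=-\sum_t\partial_{W(t)}(V_t\phi_{T,b})$. Integration by parts, which \eqref{Bound} justifies, gives
\begin{equation}\label{Parts}
\frac{\partial h_{r,d}(T)}{\partial T}=\sum_{t=1}^{r-1}\int V_t\,\phi_{T,b}\,\frac{\partial I^W_{r,d}}{\partial W(t)}\,dW,
\end{equation}
with the derivatives taken as distributions.

Write $t=r_1$ and $r_2=r-t$. As a function of $W(t)$, the truncation is a step function, with jumps at the values $d_1-r_1d/r=k/r$ for $d_1\in\ZZ$. When $W(t)$ increases through $k/r$, the words affected in \eqref{Trunc} are those having an initial subword of class $(r_1,d_1)$. For each of them, the factor at the end of that subword increases by $1$. Let $W'$ and $W''$ be the restrictions of $W$ to $[0,r_1]$ and $[r_1,r]$, each with its chord subtracted. When $W(t)=k/r$, the remaining factors are exactly those defining $I^{W'}_{r_1,d_1}$ and $I^{W''}_{r_2,d_2}$. By \eqref{Product}, the jump is therefore
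\[
q^{-k^2/2N}\,y^{-3k}\,I^{W'}_{r_1,d_1}\,I^{W''}_{r_2,d_2}.
\]

The variables $W'$, $W''$, and $W(t)$ are independent. The first two have the densities $\phi_{T,b}$ for the ranks $r_1$ and $r_2$, because the parabola $W_0$ minus a chord is the corresponding parabola on the shorter interval. At $W(t)=k/r$, we have $V_t=-(k-3Nb/T)/2rT$, and by \eqref{Marginal} the density of $W(t)$ is
\[
r\sqrt{\frac{2T}N}\,\exp\Big(-\frac{2\pi T}N\Big(k+\frac{3Nb}T\Big)^2\Big).
\]
Substituting into \eqref{Parts} and using $\exp(-12\pi kb)\,y^{-3k}=e(-3kz')$ gives \eqref{Flow}. \qed

\subsection{Proof of Theorem \ref{Refined}(iii)}

The exponents of $q$ in $I_{r,d}$ lie in $d^2/2r-d/2-r/8+\ZZ$. The same then holds for each term \eqref{Terms}, which gives the first formula. The function $\wh h_{r,d}$ is visibly invariant under $z\mapsto z+1$. Conjugating this by the second formula gives the third. It remains to prove the second formula.

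\subsubsection{Displacements as contours}
We use Kronecker's function (cf.\ \cite{Za2})
\[
\Phi(w,u):=-\frac{\eta^3\,\vartheta(w+u)}{\vartheta(w)\,\vartheta(u)}.
\]
It is $1$-periodic in $w$ with simple poles on $\ZZ+\tau\ZZ$, and $\Phi(w+\tau,u)=e(-u)\Phi(w,u)$. For $0<\im w<\tau_2$, it equals $\sum_{m\in\ZZ}e(mw)/(1-q^me(u))$. Hence, whenever $t:=\im w/\tau_2$ is not an integer,
\[
\Phi(w,u)=\sum_{m\in\ZZ}e(mw)\,\frac{(q^me(u))^{-\lfloor t\rfloor}}{1-q^me(u)}.
\]
These Fourier coefficients are the last factors in \eqref{ClosedEq}. So if no $t_\ell$ is an integer, the sum over $m$ in \eqref{ClosedEq} equals
\begin{equation}\label{Contour}
\int_{[0,1]^{n-1}}\prod_\ell\Phi(w_\ell,u_\ell)\prod_i\theta\big(r_i\tau,\;r_i(v+\rho_iz)-w_i+w_{i-1}\big)\,ds,
\end{equation}
where $w_\ell:=s_\ell+t_\ell\tau$, $w_0:=0$, and $w_n:=d\tau$.

\subsubsection{Averaging over the contours}
For $p\in\CC$, let
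\[
Z(\tau,z,p):=\sum_{d\in\ZZ}\wh h_{r,d}(\tau,z)\,\bar q^{\,d^2/2r}e(d\bar p).
\]
Average \eqref{ClosedEq} over $W$ with $T=\tau_2$ and $b=\im z$. Then multiply by $\exp(-2\pi\tau_2d^2/r)\,e(d\bar p)$ and sum over $d$. The left-hand side becomes $B_r(v)Z$.

On the right, put $t_0:=0$, $t_n:=d$, and $\delta_i:=t_i-t_{i-1}=W(R_i)-W(R_{i-1})+r_id/r$. Since $\sum r_i\rho_i=0$, the product of $\exp(-2\pi\tau_2d^2/r)$ with the exponentials in \eqref{Marginal} is
\[
\prod_i\exp\Big(-\frac{2\pi\tau_2}{r_i}\Big(\delta_i-\frac{3r_i\rho_i\im z}{\tau_2}\Big)^2\Big).
\]
The $i$-th theta function in \eqref{Contour} is $O\big(\exp(\pi\tau_2\delta_i^2/r_i+C|\delta_i|)\big)$. The function $\Phi$ is locally integrable in $w$, and grows at most exponentially under translation by $\tau\ZZ$. So all sums and integrals converge absolutely.

Now translate each $w_\ell$ by a multiple of $\tau$ so that $0\leq t_\ell<1$, and translate $w_n$ to $0$. Let $g_i\tau$ be the amount by which $w_i-w_{i-1}$ decreases. The sum over $d$ and over the translations becomes a sum over all $g\in\ZZ^n$. By \eqref{rho}, the multipliers of the $\Phi$'s and the factor $e(d(2\rho_nz-v))$ combine to $\prod_ie(g_i(2\rho_iz-v))$. We obtain
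\begin{equation}\label{Folded}
B_r(v)Z=\sqrt{\frac r{2\tau_2}}\sum_{r_1+\cdots+r_n=r}\prod_iG_{r_i}\int_{[0,1)^{2n-2}}\prod_\ell\Phi(w_\ell,u_\ell)\prod_i\kappa_{r_i}(w_i-w_{i-1},\rho_iz)\,ds\,dt,
\end{equation}
where now $w_0=w_n=0$. Here, writing $\delta:=\im\omega/\tau_2$ and $\varepsilon:=\delta-3a\im\zeta/\tau_2$,
\[
\kappa_a(\omega,\zeta):=\sqrt{\frac{2\tau_2}a}\sum_{m,g\in\ZZ}e\Big(\frac{am^2\tau}2+m\big(a(v+\zeta)-\omega\big)+g(2\zeta-v-m\tau)+(g+\delta)\bar p\Big)\exp\Big(-\frac{2\pi\tau_2(g+\varepsilon)^2}a\Big).
\]

\begin{lem}\label{Poisson}
We have
\[
\kappa_a(\omega,\zeta)=e\big(\delta(v-2\zeta)\big)\exp\Big(-\frac{\pi a}{2\tau_2}\Big[(\bar p+3\bar\zeta-v-\zeta)^2-9(\zeta-\bar\zeta)^2\Big]\Big)\,L_a(\omega,\zeta),
\]
where the following sum runs over $\lambda=m\tau+j\in\ZZ\tau+\ZZ$:
\[
L_a(\omega,\zeta):=\sum_\lambda(-1)^{amj}\exp\Big(\frac\pi{\tau_2}\Big[-\frac a2|\lambda|^2+\lambda\big(a(\bar p+3\bar\zeta)-\bar\omega\big)-\bar\lambda\big(a(v+\zeta)-\omega\big)\Big]\Big).
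\]
\end{lem}
\begin{proof}
Let $x_0:=2\zeta-v+\bar p$. Poisson summation in $g$ gives $\kappa_a=\sum_\lambda e(\Psi_\lambda)$, with
\[
\Psi_\lambda=\frac{am^2\tau}2+m\big(a(v+\zeta)-\omega\big)+\delta\bar p+\frac{ia}{4\tau_2}(x_0-\lambda)^2-\varepsilon(x_0-\lambda).
\]
Substitute $m=(\lambda-\bar\lambda)/2i\tau_2$ and $\varepsilon=\big(\omega-\bar\omega-3a(\zeta-\bar\zeta)\big)/2i\tau_2$. The parts of $\Psi_\lambda$ of degrees $2$, $1$, and $0$ in $(m,j)$ are, respectively,
\begin{gather*}
\frac{ia}{4\tau_2}|\lambda|^2-\frac{amj}2,\qquad
\frac1{2i\tau_2}\Big[\lambda\big(a(\bar p+3\bar\zeta)-\bar\omega\big)-\bar\lambda\big(a(v+\zeta)-\omega\big)\Big],\\
\delta(v-2\zeta)+\frac{ia}{4\tau_2}\Big[\big(x_0-3(\zeta-\bar\zeta)\big)^2-9(\zeta-\bar\zeta)^2\Big].\qedhere
\end{gather*}
\end{proof}

Insert this into \eqref{Folded}. By \eqref{rho}, the factors $e(\delta_i(v-2\rho_iz))$ multiply to $\prod_\ell e(t_\ell u_\ell)$. Set
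\[
\widetilde\Phi(w,u):=e(u\im w/\tau_2)\,\Phi(w,u),\qquad \sigma:=\sum_ir_i\rho_i^2.
\]
Both $\widetilde\Phi$ and $L_a$ are periodic in their first argument under $\ZZ+\tau\ZZ$. Using $\sum r_i\rho_i=0$ once more, we arrive at
\begin{multline}\label{Torus}
B_r(v)Z=\sqrt{\frac r{2\tau_2}}\,\exp\Big(-\frac{\pi r(\bar p-v)^2}{2\tau_2}\Big)\sum_{r_1+\cdots+r_n=r}\exp\Big(\frac{2\pi\sigma(2z^2-3|z|^2)}{\tau_2}\Big)\prod_iG_{r_i}\\
\times\int_{(\CC/(\ZZ+\tau\ZZ))^{n-1}}\prod_\ell\widetilde\Phi(w_\ell,u_\ell)\prod_iL_{r_i}(w_i-w_{i-1},\rho_iz),
\end{multline}
where the integral is taken against the invariant probability measure.

\subsubsection{The modular transformation}
Replace $\tau$ by $-1/\tau$, and divide each of $z,v,p,w_\ell,\lambda$ by $\tau$. Then $\tau_2$ is divided by $|\tau|^2$. So each product of a holomorphic and an antiholomorphic variable, divided by $\tau_2$, is unchanged. The sign $(-1)^{amj}$ is also unchanged, and therefore so is $L_a$. On the other hand, $z^2/\tau_2$ becomes $z^2/\tau_2-2iz^2/\tau$, and similarly for $v$ and $p$. Together with the transformation laws of $\eta$, $\theta$, and $\vartheta$, this shows that the factors in \eqref{Torus} acquire the following multipliers:
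\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|l}
\text{factor}&\text{multiplier}\\\hline
\sqrt{r/2\tau_2}\,\exp\big(-\pi r(\bar p-v)^2/2\tau_2\big)&|\tau|\,e\big(rv^2/2\tau-r\bar p^2/2\bar\tau\big)\\
\exp\big(2\pi\sigma(2z^2-3|z|^2)/\tau_2\big)&e(-4\sigma z^2/\tau)\\
G_a&(-1)^a\,\tau^{-1}\,e\big(-(4a^3+2a)z^2/3\tau\big)\\
\widetilde\Phi&\tau\\
B_r(v)&e\big(rv^2/2\tau+(r^3-r)z^2/6\tau\big)
\end{array}
\]
There are $n$ factors $G$ and $n-1$ factors $\widetilde\Phi$. By \eqref{rho},
\[
4\sigma+\sum_i\frac{4r_i^3+2r_i}3=\frac{4r^3+2r}3.
\]
So every summand of \eqref{Torus} has the same multiplier. Dividing by $B_r(v)$ gives
\begin{equation}\label{ZLaw}
Z\Big(-\frac1\tau,\frac z\tau,\frac p\tau\Big)=(-1)^r\,\frac{|\tau|}\tau\,e\Big(\frac{M_rz^2}\tau-\frac{r\bar p^2}{2\bar\tau}\Big)\,Z(\tau,z,p).
\end{equation}

Finally, $Z=\sum_{d\bmod r}\wh h_{r,d}\,\chi_d$, where $\chi_d(\tau,p):=\sum_{j\equiv d\,(r)}\bar q^{\,j^2/2r}e(j\bar p)$. The $\chi_d$ are linearly independent functions of $p$, and Poisson summation gives
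\[
\chi_d\Big(-\frac1\tau,\frac p\tau\Big)=\sqrt{\frac{i\bar\tau}r}\;e\Big(-\frac{r\bar p^2}{2\bar\tau}\Big)\sum_{d'\bmod r}e\Big(\frac{dd'}r\Big)\chi_{d'}(\tau,p).
\]
Compare the coefficients of $\chi_{d'}$ in \eqref{ZLaw} and invert the finite Fourier transform. Since $|\tau|=\sqrt{-i\tau}\sqrt{i\bar\tau}$ and $\sqrt{-i\tau}/\tau=-i/\sqrt{-i\tau}$, the result is the second formula of (iii). \qed

\subsection{Proof of Theorem \ref{Main}}

Fix $\tau$. For $z$ in a small punctured disk about $0$, define
\[
g_{r,d}(\tau,z;T):=4\pi iz\;h_{r,d}(\tau,z;T,z/2i).
\]
This corresponds to $z'=0$ in \eqref{Flow}. Exchanging $(r_1,d_1)$ and $(r_2,d_2)$ changes the sign of $k$ and fixes $N$. So for $z'=0$, the part of \eqref{Flow} coming from the summand $k$ in $k-3Nb/T$ cancels. Integrating the remainder from $T$ to $\infty$ and using Theorem \ref{Refined}(i), we find
\begin{multline*}
g_{r,d}(\tau,z;T)=4\pi iz\,h_{r,d}(\tau,z)+\frac3{8\sqrt2\,\pi}{\sum}'\sqrt N\,q^{-k^2/2N}\\
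\times\int_T^\infty g_{r_1,d_1}(\tau,z;s)\,g_{r_2,d_2}(\tau,z;s)\,\exp\Big(-\frac{2\pi k^2s}N+\frac{9\pi Nz^2}{2s}\Big)\frac{ds}{s^{3/2}}.
\end{multline*}
By Proposition \ref{Closed}, the first term is holomorphic at $z=0$, with value $f_{r,d}(\tau)$. Induction on $r$ now shows that $g_{r,d}$ is holomorphic at $z=0$, and bounded near $z=0$ uniformly for $T\geq\tau_2$. Setting $z=0$ recovers the recursion \eqref{Recursion}. Thus
\[
g_{r,d}(\tau,0;\tau_2)=\wh f_{r,d}(\tau).
\]

The function $h_{r,d}(\tau,z;\tau_2,(z-z')/2i)$ is holomorphic for $z$ in the punctured disk and $z'\in\CC$. On the totally real surface $z'=\bar z$, it equals $\wh h_{r,d}$. The first two formulas of Theorem \ref{Refined}(iii) therefore extend to all $z'$, where in the second one $z'$ is replaced by $z'/\bar\tau$ on the left. Set $z'=0$, multiply by $4\pi iz$, and let $z\to0$. The first formula gives the law for $\tau\mapsto\tau+1$. The second gives
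\[
\tau\,\wh f_{r,d}(-1/\tau)=\frac{(-1)^{r-1}\,i}{\sqrt r\,\sqrt{-i\tau}}\sum_{d'\bmod r}e\Big(-\frac{dd'}r\Big)\,\wh f_{r,d'}(\tau).
\]
Since $i/\tau=(-i\tau)^{-1}$, this is the law for $\tau\mapsto-1/\tau$. \qed

\begin{thebibliography}{MNVW}

\bibitem[Al1]{Al1} S.~Alexandrov, \emph{Vafa--Witten invariants from modular anomaly}, Commun. Number Theory Phys. \textbf{15} (2021).

\bibitem[Al2]{Al2} S.~Alexandrov, \emph{Rank $N$ Vafa--Witten invariants, modularity and blow-up}, Adv. Theor. Math. Phys. \textbf{25} (2021).

\bibitem[ABMP]{ABMP} S.~Alexandrov, S.~Banerjee, J.~Manschot, and B.~Pioline, \emph{Indefinite theta series and generalized error functions}, Selecta Math. \textbf{24} (2018).

\bibitem[AMP]{AMP} S.~Alexandrov, J.~Manschot, and B.~Pioline, \emph{S-duality and refined BPS indices}, Comm. Math. Phys. \textbf{380} (2020).

\bibitem[Ar]{Ar} J.~Arthur, \emph{A trace formula for reductive groups II: applications of a truncation operator}, Compositio Math. \textbf{40} (1980).

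\bibitem[Bo]{Bo} R.~Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. \textbf{132} (1998).

\bibitem[BM]{BM} K.~Bringmann and J.~Manschot, \emph{From sheaves on $\PP^2$ to a generalization of the Rademacher expansion}, Amer. J. Math. \textbf{135} (2013).

\bibitem[CM]{CM} A.~Chattopadhyaya and J.~Manschot, \emph{Appell functions for general lattices}, preprint (2025).

\bibitem[DMZ]{DMZ} A.~Dabholkar, S.~Murthy, and D.~Zagier, \emph{Quantum black holes, wall crossing, and mock modular forms}, arXiv:1208.4074.

\bibitem[Go1]{Go1} L.~G\"ottsche, \emph{The Betti numbers of the Hilbert scheme of points on a smooth projective surface}, Math. Ann. \textbf{286} (1990).

\bibitem[Go2]{Go2} L.~G\"ottsche, \emph{Theta functions and Hodge numbers of moduli spaces of sheaves on rational surfaces}, Comm. Math. Phys. \textbf{206} (1999).

\bibitem[GPS]{GPS} M.~Gross, R.~Pandharipande, and B.~Siebert, \emph{The tropical vertex}, Duke Math. J. \textbf{153} (2010).

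\bibitem[Joy]{Joy} D.~Joyce, \emph{Configurations in abelian categories IV: invariants and changing stability conditions}, Adv. Math. \textbf{217} (2008).

\bibitem[Kl]{Kl} A.~Klyachko, \emph{Moduli of vector bundles and numbers of classes}, Funct. Anal. Appl. \textbf{25} (1991).

\bibitem[Man]{Man} T.~Mandel, \emph{Scattering diagrams, theta functions, and refined tropical curve counts}, arXiv:1503.06183.

\bibitem[M1]{M1} J.~Manschot, \emph{Sheaves on $\PP^2$ and generalized Appell functions}, Adv. Theor. Math. Phys. \textbf{21} (2017).

\bibitem[M2]{M2} J.~Manschot, \emph{Vafa--Witten theory and iterated integrals of modular forms}, Comm. Math. Phys. \textbf{371} (2019).

\bibitem[MM]{MM} J.~Manschot and S.~Mozgovoy, \emph{Intersection cohomology of moduli spaces of sheaves on surfaces}, Selecta Math. \textbf{24} (2018).

\bibitem[MNVW]{MNVW} J.~Minahan, D.~Nemeschansky, C.~Vafa, and N.~Warner, \emph{E-strings and $N=4$ topological Yang--Mills theories}, Nuclear Phys. B \textbf{527} (1998).

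\bibitem[Moz]{Moz} S.~Mozgovoy, \emph{Invariants of moduli spaces of stable sheaves on ruled surfaces}, arXiv:1302.4134.

\bibitem[Re]{Re} M.~Reineke, \emph{The Harder--Narasimhan system in quantum groups and cohomology of quiver moduli}, Invent. Math. \textbf{152} (2003).

\bibitem[To]{To} Y.~Toda, \emph{Generalized Donaldson--Thomas invariants on the local projective plane}, J. Differential Geom. \textbf{106} (2017).

\bibitem[VW]{VW} C.~Vafa and E.~Witten, \emph{A strong coupling test of S-duality}, Nuclear Phys. B \textbf{431} (1994).

\bibitem[Yo1]{Yo1} K.~Yoshioka, \emph{The Betti numbers of the moduli space of stable sheaves of rank $2$ on $\PP^2$}, J. Reine Angew. Math. \textbf{453} (1994).

\bibitem[Yo2]{Yo2} K.~Yoshioka, \emph{Chamber structure of polarizations and the moduli of stable sheaves on a ruled surface}, Internat. J. Math. \textbf{7} (1996).

\bibitem[Za1]{Za1} D.~Zagier, \emph{Nombres de classes et formes modulaires de poids $3/2$}, C. R. Acad. Sci. Paris \textbf{281} (1975).

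\bibitem[Za2]{Za2} D.~Zagier, \emph{Periods of modular forms and Jacobi theta functions}, Invent. Math. \textbf{104} (1991).

\bibitem[Zw]{Zw} S.~Zwegers, \emph{Mock theta functions}, Ph.D. thesis, Utrecht University (2002).

\end{thebibliography}

\end{document}
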